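\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{construction}[theorem]{Construction}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\newcommand{\BC}{{\mathbb{C}}}
\newcommand{\F}{{\mathbb{F}}}
\newcommand{\Q}{{\mathbb{Q}}}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\Kb}{\overline{K}}
\newcommand{\Gt}{\widetilde{G}}

\begin{document}

\title[Flag varieties of inner type]
{Anisotropic flag varieties of inner type with points of coprime degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that a twisted flag variety of inner type can have a zero-cycle of
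degree~$1$ and no rational point. This settles the inner case of a question of
Veisfeiler; Parimala's counterexample to the general question comes from a
unitary group.

More precisely, let $k$ be a field of any characteristic that has a central
division algebra of degree~$6$. We give an anisotropic group of type $E_8$ over
$k(t)$ whose $57$-dimensional flag variety has closed points of degrees $2$
and~$3$. Over a larger field, the same variety has closed points of every degree
except~$1$.

We also determine all counterexamples for absolutely simple groups, inner or
outer, over the fields $\BC((t_1))\cdots((t_r))$. They all come from one subgroup
$(\Z/6\Z)^3$ of~$E_8$. Apart from this exception, a finite abelian group of
automorphisms of a complex simple group fixes a point of a flag variety as soon
as each of its Sylow subgroups does.
\end{abstract}

\maketitle

\section{Introduction}
\label{S:intro}

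Let $G$ be a semisimple group over a field $K$, and let $\Delta$ be its Dynkin
diagram. For every Galois-stable subset $\Theta$ of $\Delta$, the \emph{twisted
flag variety} $X_\Theta$ is the smooth projective variety over $K$ that
parametrizes the parabolic subgroups of $G$ whose Levi factors have diagram
$\Delta\setminus\Theta$. Quadrics and Severi--Brauer varieties are the most
familiar examples. The \emph{index} of a variety is the greatest common divisor
of the degrees of its closed points. In 1969 Veisfeiler~\cite{veisfeiler} asked:

\begin{question}
\label{Q:veisfeiler}
Does every twisted flag variety of index $1$ have a rational point\/\textup{?}
\end{question}

The answer is `yes' for quadrics, for Severi--Brauer varieties, and for several
other families (see~\S\ref{S:related}), but Parimala~\cite{parimala} showed that
in general it is `no'. Her example comes from a unitary group, so the Galois
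group acts nontrivially on~$\Delta$. When this action is trivial, $G$ and its
flag varieties are said to be of \emph{inner type}. To our knowledge, this case
of the question has remained open.

\begin{question}
\label{Q:inner}
Does every twisted flag variety of inner type and of index $1$ have a rational
point\/\textup{?}
\end{question}

We show that the answer is again `no', even for a group that is both simply
connected and adjoint, and that therefore has trivial Tits algebras. We number
the vertices of Dynkin diagrams as Bourbaki does. Thus in type $E_8$ the
varieties $X_8$, $X_7$, and $X_{7,8}$ correspond to Levi factors of types $E_7$,
$E_6+A_1$, and~$E_6$, and their dimensions are $57$, $83$, and~$84$.

\begin{theorem}
\label{T:main}
Let $k$ be a field that has a central division algebra of degree~$6$, and let $K$
be $k(t)$ or $k((t))$. Then there is an anisotropic group of type $E_8$ over $K$
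for which each of $X_8$, $X_7$, and $X_{7,8}$ has separable closed points of
degrees $2$ and~$3$.
\end{theorem}

There is no restriction on the characteristic. For instance, $K$ can be $\Q(t)$,
$\F_p(s,t)$, or $\BC(x,y,t)$.

Springer's theorem says that an anisotropic quadratic form stays anisotropic over
extensions of odd degree. The torsion primes of $E_8$ are $2$, $3$, and~$5$, so
one might hope that an anisotropic group of type $E_8$ stays anisotropic over
extensions of degree prime to~$30$. In fact no condition on the degree is enough.

\begin{corollary}
\label{C:alldegrees}
In every characteristic there is a field $F$ and an anisotropic group of type
$E_8$ over $F$ whose variety $X_8$ has a separable closed point of degree $n$ for
every~$n\ge2$.
\end{corollary}

Over fields of iterated Laurent series we can answer Question~\ref{Q:veisfeiler}
completely. For the rest of this section let $k$ be algebraically closed of
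characteristic~$0$, and put $k_r=k((t_1))\cdots((t_r))$. The group of type $E_8$
over $k$ has a well-known subgroup $J\cong(\Z/6\Z)^3$, whose definition we recall
in Section~\ref{S:grouptheory}.

\begin{theorem}
\label{T:laurent}
Let $G$ be an absolutely simple group over~$k_r$, of inner or outer type. A
twisted flag variety $X_\Theta$ of $G$ has index $1$ and no rational point if and
only if $G$ is the twist of the split group of type $E_8$ by a continuous
surjection $\Gal(\overline{k_r}/k_r)\to J$ and $\Theta$ is a nonempty subset
of~$\{7,8\}$. In particular, such varieties exist if and only if~$r\ge3$.
\end{theorem}

The same result can be stated without mentioning twists.

\begin{theorem}
\label{T:fixed}
Let $G_0$ be a simple adjoint group over $k$, let $\Pi$ be a finite abelian
subgroup of $\Aut G_0$, and let $\Theta$ be a $\Pi$-stable subset of the Dynkin
diagram. The following are equivalent\/\textup{:}
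\begin{itemize}
\item[\textup{(a)}] Every Sylow subgroup of\/ $\Pi$ fixes a point of $X_\Theta$,
but $\Pi$ does not.
\item[\textup{(b)}] The group $G_0$ has type $E_8$, the subgroup $\Pi$ is
conjugate to $J$, and $\Theta$ is a nonempty subset of~$\{7,8\}$.
\end{itemize}
\end{theorem}

Totaro~\cite[Question~0.2]{totaro} asked, more generally, whether a homogeneous
space always has a closed point whose degree is its index. Ofek, Reichstein, and
Scavia~\cite{ORS} recently proved this for torsors over $k_r$ under groups
defined over~$k$. We obtain the counterpart for flag varieties.

\begin{corollary}
\label{C:totaro}
Let $X_\Theta$ be a twisted flag variety of a semisimple group over~$k_r$. Suppose
that $\Theta$ meets no component of type $E_8$ in a nonempty subset of~$\{7,8\}$.
Then $X_\Theta$ has a closed point whose degree is equal to its index.
\end{corollary}

Over arbitrary fields, our results leave two natural questions unanswered.

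\begin{question}
\label{Q:classical}
Is the answer to Question~\textup{\ref{Q:inner}} `yes' for groups of classical
type\/\textup{?}
\end{question}

\begin{question}
\label{Q:otherE8}
Is it `yes' in type $E_8$ when $\Theta$ is not contained in $\{7,8\}$\/\textup{?}
\end{question}

Section~\ref{S:twists} collects the facts we need about twists and parabolic
subgroups. In Section~\ref{S:H} we study a subgroup of maximal rank in $E_8$, and
in Section~\ref{S:main} we use it to prove Theorem~\ref{T:main} and
Corollary~\ref{C:alldegrees}. Section~\ref{S:grouptheory} contains the results on
finite abelian groups of automorphisms from which we deduce
Theorems~\ref{T:laurent} and~\ref{T:fixed} and Corollary~\ref{C:totaro} in
Section~\ref{S:laurent}. Section~\ref{S:related} compares our results with earlier
work.

\emph{Conventions.}
Semisimple and reductive groups are connected, and parabolic subgroups are smooth.
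A semisimple group over $K$ is \emph{anisotropic} if it has no proper parabolic
subgroup defined over~$K$. Cohomology is flat cohomology, which for smooth groups
agrees with Galois cohomology. We write $[D]$ for the Brauer class of a central
simple algebra~$D$, and $\Pi_p$ for the Sylow $p$-subgroup of a finite abelian
group~$\Pi$.

\section{Twists and parabolic subgroups}
\label{S:twists}

Our references for the structure theory of semisimple groups are \cite{borel-tits}
and~\cite{tits:classification}.

Let $G$ be a semisimple group over a field~$K$. Its minimal parabolic
$K$-subgroups are conjugate, and their type is a subset $\delta(G)$ of $\Delta$,
the set of \emph{distinguished} vertices. The variety $X_\Theta$ has a rational
point if and only if $\Theta\subseteq\delta(G)$, and in that case it contains an
affine space as a dense open subvariety. If $S$ is a maximal split torus of $G$,
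then the centralizer of $S$ has diagram $\Delta\setminus\delta(G)$, and if $G$ is
of inner type then $\dim S=\#\delta(G)$.

The adjoint quotient $M$ of the centralizer of $S$ is the \emph{anisotropic
kernel} of~$G$. The parabolic subgroups of $M$ correspond to the parabolic
subgroups of $G$ that lie in a given minimal parabolic $K$-subgroup, so for every
extension $L/K$ we have
\begin{equation}
\label{EQ:kernel}
\delta(G_L)=\delta(G)\cup\delta(M_L).
\end{equation}

Tits~\cite[Table~II]{tits:classification} shows that if $G$ has type $E_8$, then
$\delta(G)$ is one of the sets
\begin{equation}
\label{EQ:tits}
\emptyset,\quad\{1\},\quad\{8\},\quad\{1,8\},\quad\{7,8\},\quad\{1,6,7,8\},
\quad\Delta.
\end{equation}
When $\delta(G)=\{1,8\}$ the anisotropic kernel has type~$D_6$.

In general, the adjoint quotient of $G$ is a product of Weil restrictions
$R_{K_j/K}G_j$, where each $K_j/K$ is finite and separable and each $G_j$ is
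absolutely simple. Correspondingly $X_\Theta=\prod_j R_{K_j/K}Y_j$, where $Y_j$ is
a twisted flag variety of~$G_j$.

\begin{lemma}
\label{L:factors}
If $X_\Theta$ has index $1$ and no $K$-point, then some $Y_j$ has index $1$ and no
$K_j$-point.
\end{lemma}

\begin{proof}
If $X_\Theta$ has a point over a finite extension $L$, then $Y_j$ has a point over
each field factor of $K_j\otimes_KL$. The degrees of these factors over $K_j$ add
up to $[L:K]$, so the index of $Y_j$ divides $[L:K]$. Thus every $Y_j$ has
index~$1$. Since $X_\Theta(K)=\prod_jY_j(K_j)$, some $Y_j(K_j)$ is empty.
\end{proof}

Suppose $G$ is the twist of a split group $G_0$ by a cocycle $\sigma\mapsto
y_\sigma$ from $\Gal(K'/K)$ to $(\Aut G_0)(K')$. We write $X^0_\Theta$ for the flag
variety of $G_0$ of type~$\Theta$. Then
\begin{equation}
\label{EQ:points}
X_\Theta(K)=\{P\in X^0_\Theta(K') : y_\sigma\cdot\sigma(P)=P
\text{ for all }\sigma\}.
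\end{equation}

Now let $k$ be algebraically closed of characteristic $0$ and let $K=k_r$. The
absolute Galois group $\Gamma$ of $K$ is isomorphic to $\widehat{\Z}^r$, and every
finite extension of $K$ is isomorphic to $k_r$ over~$k$
(see~\cite[\S5]{gille-reichstein}). Chernousov, Gille, and
Reichstein~\cite[Thm.~1.1]{CGR} show that every linear algebraic group over $k$
has a finite subgroup to which all of its torsors over extension fields of $k$ can
be reduced. Applying this to automorphism groups, we see that every adjoint
semisimple group over $K$ is the twist of a group $G_0$ over $k$ by a continuous
homomorphism $\varphi\colon\Gamma\to(\Aut G_0)(k)$. The image $\Pi$ of $\varphi$ is
finite and abelian.

The next lemma is a standard form of the fixed point method;
compare~\cite[Appendix]{reichstein-youssin} and~\cite[\S3]{ORS}.

\begin{lemma}
\label{L:dictionary}
Let $X_\Theta$ be a flag variety of the twist of $G_0$ by~$\varphi$.
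\begin{itemize}
\item[\textup{(a)}] The variety $X_\Theta$ has a point over a finite extension $L$
of $K$ if and only if $\varphi(\Gal(\Kb/L))$ fixes a point of $X^0_\Theta(k)$.
\item[\textup{(b)}] The variety $X_\Theta$ has index $1$ if and only if every
$\Pi_p$ fixes a point of $X^0_\Theta(k)$.
\end{itemize}
\end{lemma}

\begin{proof}
By~\eqref{EQ:points}, a fixed point in $X^0_\Theta(k)$ is an $L$-point
of~$X_\Theta$. For the converse, note that the rank-$r$ valuation of $K$ is
henselian, so it extends uniquely to~$\Kb$, with residue field~$k$. Since
$X^0_\Theta$ is proper, we get a reduction map $X^0_\Theta(\Kb)\to X^0_\Theta(k)$.
This map is constant on $\Gamma$-orbits and commutes with $(\Aut G_0)(k)$, so it
sends every $L$-point of $X_\Theta$ to a point fixed by $\varphi(\Gal(\Kb/L))$.
This proves~(a).

If $[L:K]$ is prime to $p$, then $\varphi(\Gal(\Kb/L))$ contains~$\Pi_p$. On the
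other hand, the fixed field of $\varphi^{-1}(\Pi_p)$ has degree prime to~$p$. Thus
(b) follows from~(a).
\end{proof}

\section{A subgroup of type $A_1+A_2+A_5$}
\label{S:H}

In this section $k$ is an arbitrary field and $E$ is the split group of type $E_8$
over~$k$. Fix a split maximal torus $T$ and simple roots
$\alpha_1,\ldots,\alpha_8$. The lowest root $\alpha_0$ satisfies
\begin{equation}
\label{EQ:lowest}
3\alpha_2+(2\alpha_1+4\alpha_3)
+(\alpha_0+2\alpha_8+3\alpha_7+4\alpha_6+5\alpha_5)=-6\alpha_4,
\end{equation}
and the same relation holds among the coroots. Let $\lambda$ be the cocharacter of
$T$ with $\langle\lambda,\alpha_4\rangle=1$ and $\langle\lambda,\alpha_i\rangle=0$
for the other simple roots. Let $C$ be the subgroup scheme $\lambda(\mu_6)$, and
let $H$ be the identity component of the centralizer of $C$ in~$E$.

Since $C$ is diagonalizable, $H$ is smooth and reductive, and
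$\Lie H=(\Lie E)^C$ (see~\cite[\S A.8]{CGP}). The roots of $H$ are the roots
$\alpha$ of $E$ with $\langle\lambda,\alpha\rangle\equiv0\bmod6$. A basis for them
is obtained by deleting $\alpha_4$ from the extended Dynkin diagram, which leaves
the three chains
\[
(\alpha_2),\qquad(\alpha_1,\alpha_3),\qquad
(\alpha_0,\alpha_8,\alpha_7,\alpha_6,\alpha_5).
\]
The common kernel of these roots is $C$, so $C$ is the center of~$H$.

\begin{lemma}
\label{L:H}
We have $H\cong(\SL_2\times\SL_3\times\SL_6)/N$, where $N$ is the image of $\mu_6$
under the map $z\mapsto(z^3,z^2,z)$.
\end{lemma}

\begin{proof}
The three chains identify the simply connected cover of $H$ with
$\SL_2\times\SL_3\times\SL_6$. The order of the kernel of the covering map is the
index of the coroot lattice of $H$ in that of $E$, which is $6$
by~\eqref{EQ:lowest}. In $\SL_n$, with simple coroots
$\beta_1^\vee,\ldots,\beta_{n-1}^\vee$, a scalar $w\in\mu_n$ is equal to
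$\prod_j\beta_j^\vee(w^j)$. Evaluating the coroot form of~\eqref{EQ:lowest} at
$z\in\mu_6$, we find that $(z^3,z^2,z)$ lies in the kernel. So the kernel is~$N$.
\end{proof}

Let $K$ be an extension of~$k$. Since $H/C=\PGL_2\times\PGL_3\times\PGL_6$, a class
in $H^1(K,H)$ gives a triple $(Q,B,D)$ of central simple $K$-algebras of degrees
$2$, $3$, and~$6$. The corresponding twist of $H$ has simply connected cover
$\SL_1(Q)\times\SL_1(B)\times\SL_1(D)$.

\begin{lemma}
\label{L:algebras}
A triple $(Q,B,D)$ comes from $H^1(K,H)$ if and only if $[Q]=3[D]$ and
$[B]=2[D]$.
\end{lemma}

\begin{proof}
By Lemma~\ref{L:H}, the map $(a,b,c)\mapsto(ac^{-3},bc^{-2})$ identifies
$C=(\mu_2\times\mu_3\times\mu_6)/N$ with $\mu_2\times\mu_3$. The connecting map
\[
H^1(K,H/C)\to H^2(K,C)=\Br(K)[2]\times\Br(K)[3]
\]
therefore sends $(Q,B,D)$ to $([Q]-3[D],\,[B]-2[D])$. Its kernel is the image of
$H^1(K,H)$.
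\end{proof}

The next lemma will supply our closed points.

\begin{lemma}
\label{L:isotropic}
Let $G$ be the twist of $E_K$ by a cocycle with values in $H$, and let $(Q,B,D)$
be the associated triple. If $D$ is not a division algebra, then
$\{7,8\}\subseteq\delta(G)$.
\end{lemma}

\begin{proof}
The group $G$ contains the twist $H'$ of~$H$. The Schur index of $D$ is $1$, $2$,
or~$3$.

If it is $1$ or $2$, then $B$ is split by Lemma~\ref{L:algebras}, and $D$ is a
$3\times3$ matrix algebra over a quaternion algebra. Each of $\SL_1(B)$ and
$\SL_1(D)$ then contains a $2$-dimensional split torus. Hence $\#\delta(G)\ge4$,
and the list~\eqref{EQ:tits} gives the result.

If it is $3$, then $Q$ is split, $B$ is a division algebra, and $D$ is a
$2\times2$ matrix algebra over a division algebra of degree~$3$. So $H'$ contains
a $2$-dimensional split torus $S$ whose centralizer in $H'$ has root system
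$A_2+A_2+A_2$. By~\eqref{EQ:tits} we only have to rule out $\delta(G)=\{1,8\}$. In
that case $S$ would be a maximal split torus of $G$, and its centralizer in $G$
would have root system~$D_6$. The two centralizers share a maximal torus, so the
Weyl group of $A_2+A_2+A_2$ would embed in that of~$D_6$. This is impossible,
because $6^3$ does not divide $2^5\cdot6!$.
\end{proof}

The last lemma of this section will rule out rational points.

\begin{lemma}
\label{L:parabolic}
If $P$ is a proper parabolic subgroup of $E_K$ that contains $C_K$, then
$P\cap H_K$ is a proper parabolic subgroup of~$H_K$.
\end{lemma}

\begin{proof}
We may assume that $K=k$ is algebraically closed. The group $H$ acts on the closed
subscheme $Y$ of $C$-fixed points of~$E/P$. Let $y\in Y(k)$ have stabilizer $P_y$
in~$E$. The tangent space of $Y$ at $y$ is $(\Lie E/\Lie P_y)^C$, and
$\Lie H=(\Lie E)^C$ maps onto it because $C$ is diagonalizable. It follows that
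$Y$ is smooth at $y$ and that the orbit map $H\to Y$ is smooth. Thus every
$H$-orbit in $Y$ is open, and hence also closed. In particular $P\cap H$ is smooth
and $H/(P\cap H)$ is projective, so $P\cap H$ is parabolic in~$H$.

Suppose $P$ contains~$H$. Then $P$ contains $T$, so its roots are the $\alpha$ with
$\langle\chi,\alpha\rangle\ge0$, for some cocharacter $\chi$ of~$T$. The roots of
$H$ are closed under negation and span a lattice of rank $8$, so $\chi=0$ and
$P=E$, a contradiction.
\end{proof}

\section{Proofs of Theorem~\ref{T:main} and Corollary~\ref{C:alldegrees}}
\label{S:main}

We keep the notation of Section~\ref{S:H}. The way we produce an anisotropic group
is due to Bruhat and Tits~\cite{bruhat-tits,tits:strongly}: one twists a parahoric
subgroup so that its reductive quotient becomes anisotropic. We give a direct
argument that avoids buildings.

\begin{construction}
\label{Con:main}
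Let $D$ be a central division algebra of degree $6$ over~$k$. Write
$D=D_2\otimes D_3$, where $D_2$ and $D_3$ are division algebras of degrees $2$
and~$3$. By Lemma~\textup{\ref{L:algebras}} there are a finite Galois extension
$k'/k$ and a cocycle $z\colon\Gal(k'/k)\to H(k')$ whose associated triple is
$(D_2,D_3^{\mathrm{op}},D)$.

Let $\nu$ be the cocharacter of $H/C$ such that $\nu(s^6)$ is the image of
$\lambda(s)$, and let $\iota$ be the automorphism of $H_{k(t)}$ given by
$\nu(t)\in(H/C)(k(t))$. Let $G$ be the twist of $E_{k(t)}$ by the cocycle
\[
y_\sigma=\iota(z_\sigma)\in H(k'(t)),\qquad
\sigma\in\Gal(k'(t)/k(t))=\Gal(k'/k).
\]
Then $G$ is anisotropic over $k((t))$. Furthermore, if $\ell$ is an extension of
$k$ that splits $D_2$ or $D_3$, then $\{7,8\}\subseteq\delta(G_{\ell(t)})$.
\end{construction}

\begin{proof}
The cocharacter $\nu$ exists because $\lambda(\mu_6)=C$, and $y$ is a cocycle
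because $\iota$ is defined over~$k(t)$. The images of $y$ and $z$ in $H/C$ are
conjugate by the rational point $\nu(t)$, so the algebra of degree $6$ associated
to $y$ is~$D_{k(t)}$. The last statement now follows from Lemma~\ref{L:isotropic}.

Suppose that $G$ has a proper parabolic subgroup over $k((t))$, say of
type~$\Theta$. By~\eqref{EQ:points} there is a point $P\in X^0_\Theta(k'((t)))$
with $y_\sigma\cdot\sigma(P)=P$ for all~$\sigma$. Embed $k'((t))$ in $k'((s))$ by
setting $t=s^6$, and let $\Gal(k'/k)$ act on the coefficients of Laurent series.
Over $k'((s))$ we have $y_\sigma=\lambda(s)z_\sigma\lambda(s)^{-1}$, so the point
\[
P'(s)=\lambda(s)^{-1}\cdot P
\]
satisfies $z_\sigma\cdot\sigma(P')=P'$. Since $X^0_\Theta$ is proper, $P'$ is
defined over $k'[[s]]$. Its value $P_0\in X^0_\Theta(k')$ at $s=0$ is a proper
parabolic subgroup of $E_{k'}$, and
\begin{equation}
\label{EQ:P0}
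z_\sigma\cdot\sigma(P_0)=P_0\qquad\text{for all }\sigma\in\Gal(k'/k).
\end{equation}

We claim that $P_0$ contains~$C_{k'}$. Let $R=k'[\zeta]/(\zeta^6-1)$ be the
coordinate ring of~$\mu_6$. The automorphism $s\mapsto\zeta s$ of $R((s))$ fixes
$k'((t))$, and therefore fixes~$P$. It follows that
\[
P'(\zeta s)=\lambda(\zeta)^{-1}\cdot P'(s)
\]
in $X^0_\Theta(R((s)))$. Both sides are defined over the subring $R[[s]]$, and
they are equal there because $X^0_\Theta$ is separated. Setting $s=0$ shows that
$\lambda(\zeta)$ fixes $P_0$, which proves the claim.

By Lemma~\ref{L:parabolic}, the group $P_0\cap H_{k'}$ is a proper parabolic
subgroup of~$H_{k'}$. By~\eqref{EQ:P0} it descends to a proper parabolic
$k$-subgroup of the twist of $H$ by~$z$. But this twist is anisotropic, because
$D_2$, $D_3^{\mathrm{op}}$, and $D$ are division algebras. This contradiction
completes the proof.
\end{proof}

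\begin{proof}[Proof of Theorem~\textup{\ref{T:main}}]
Let $G$ be as in Construction~\ref{Con:main}; it is anisotropic over~$K$. Let
$\ell_2$ and $\ell_3$ be separable maximal subfields of $D_2$ and~$D_3$. Each of
the three varieties has points over $K\ell_2$ and over~$K\ell_3$. These extensions
have degrees $2$ and $3$, and there are no points over $K$, so we obtain closed
points of exactly these degrees.
\end{proof}

\begin{proof}[Proof of Corollary~\textup{\ref{C:alldegrees}}]
Let $k$ be a global field of the given characteristic, let $K=k(t)$, let $G$ be as
in Theorem~\ref{T:main}, and let $X=X_8$. For $n\ge2$ let $U_n\subset X^n$ be the
variety of $n$-tuples of distinct points, and let $Y_n=U_n/S_n$. Both varieties
are smooth and geometrically integral.

Over a separable quadratic extension of $K$ the variety $X$ contains an affine
space, so $X$ has infinitely many separable closed points of degree~$2$. It also
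has one of degree~$3$. Every $n\ge2$ is of the form $2a$ or $2a+3$, so $X$ has an
\'etale closed subscheme of degree~$n$. In other words, $Y_n(K)\neq\emptyset$.

Let $F_m$ be the function field of $Y_2\times\cdots\times Y_m$, and let $F$ be the
union of the~$F_m$. The Lang--Nishimura lemma says that if a proper variety has a
point over the function field of a variety with a smooth rational point, then it
has a rational point itself. Applying this to the flag varieties of $G$, we see
that $G$ is anisotropic over each $F_m$, and hence over~$F$.

Fix $n\ge2$. For $m\ge n$, replacing the factor $Y_n$ by $U_n$ gives a Galois field
extension of $F_m$ with group~$S_n$. In the limit we obtain a Galois extension of
$F$ with group~$S_n$. Let $F'$ be the fixed field of $S_{n-1}$. The last projection
$U_n\to X$ gives a point of~$X(F')$. Its residue field is not $F$, and $S_{n-1}$ is
a maximal subgroup of $S_n$, so its residue field is~$F'$, which has degree~$n$.
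\end{proof}

\section{Group theory}
\label{S:grouptheory}

In this section $k$ is algebraically closed of characteristic~$0$, and we identify
algebraic groups with their groups of $k$-points. Let $G$ be a simple adjoint group,
let $\Gt$ be its simply connected cover, and let $Z$ be the center of~$\Gt$. We
regard $G$ as the group of inner automorphisms in $\Aut G=\Aut\Gt$. We call a
finite abelian subgroup of $\Aut G$ \emph{irreducible} if it stabilizes no proper
parabolic subgroup. An irreducible subgroup cannot fix a nontrivial torus
pointwise, since every nontrivial cocharacter defines a proper parabolic subgroup.

We begin by defining~$J$. Suppose $x,y\in\SL_n$ have as commutator a given
primitive $n$-th root of unity. Then $y$ permutes the eigenspaces of $x$
cyclically, so these are $n$ lines, and taking determinants gives
$x^n=(-1)^{n-1}$. Likewise $y^n=(-1)^{n-1}$. Writing $x$ and $y$ in a basis
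$v,yv,\ldots,y^{n-1}v$, where $v$ is an eigenvector of $x$ with a prescribed
eigenvalue, we see that such a pair exists and is unique up to simultaneous
conjugation.

Fix a primitive sixth root of unity $\zeta$, and for $n=2,3,6$ choose
$x_n,y_n\in\SL_n$ with commutator $\zeta^{6/n}$. By Lemma~\ref{L:H}, the images of
$(x_2,x_3,x_6)$ and $(y_2,y_3,y_6)$ in $H$ commute. Their sixth powers are trivial,
because $(-1,1,-1)\in N$, and their images in $\PGL_6$ generate a group of
order~$36$. Together with $C$ they therefore generate a subgroup
\[
J\cong(\Z/6\Z)^3
\]
of $H$, which is well defined up to conjugacy. This is the subgroup generated by a
commuting triple of rank $0$ and order $6$ in the classification of Borel,
Friedman, and Morgan~\cite{BFM}.

The group $J$ is irreducible. Indeed, by Lemma~\ref{L:parabolic} a proper parabolic
subgroup of $E$ containing $J$ would meet $H$ in a proper parabolic subgroup,
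whereas each pair $x_n,y_n$ acts irreducibly on~$k^n$.

\begin{theorem}
\label{T:irreducible}
Let $\Pi$ be an irreducible finite abelian subgroup of $\Aut G$, and let $\Theta$ be
a nonempty $\Pi$-stable subset of~$\Delta$. Suppose every $\Pi_p$ fixes a point
of~$X_\Theta$. Then $G$ has type $E_8$, the subgroup $\Pi$ is conjugate to $J$, and
$\Theta\subseteq\{7,8\}$.
\end{theorem}

We will use the following classical results.
\begin{enumerate}
\item A finite subgroup of a parabolic subgroup lies in a Levi factor.
\item A finite abelian group of automorphisms of a reductive group stabilizes a
maximal torus (Borel and Mostow; see~\cite[II.5.16]{springer-steinberg}).
\item Let $L$ be a reductive group with simply connected derived group. If $p$ is
not a torsion prime of any simple factor of $L$, then every finite abelian
$p$-subgroup of $L$ lies in a torus~\cite[\S2]{steinberg}. Type $A_n$ has no torsion
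primes, types $B_n$, $C_n$, and $D_n$ have none other than~$2$, and types $E_6$ and
$E_7$ have none other than $2$ and~$3$.
\item The centralizer in $\Gt$ of an element of finite order is connected and
reductive, and up to conjugacy its root system has a basis that is a proper subset
of the extended Dynkin diagram (see~\cite[II.3.9]{springer-steinberg}
and~\cite[\S8.6]{kac}).
\end{enumerate}

For $x,y\in\Pi\cap G$, let $e(x,y)\in Z$ be the commutator of lifts of $x$ and $y$
to~$\Gt$. The pairing $e$ is bimultiplicative. Since $\Pi$ is abelian, it fixes $x$
and $y$, so $e$ takes values in the subgroup $Z^\Pi$ of $\Pi$-fixed elements. In
particular, if $\Pi_p\subseteq G$ and $p$ does not divide $\#Z^\Pi$, then $e$ is
trivial on~$\Pi_p$. For $i\in\Delta$, let $L_i$ be the standard Levi subgroup of
$\Gt$ with diagram $\Delta\setminus\{i\}$. Its derived group $L_i'$ is simply
connected.

The proof of Theorem~\ref{T:irreducible} rests on three lemmas, whose proofs come
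at the end of the section.

\begin{lemma}
\label{L:typeA}
Let $\Pi$ be a finite abelian subgroup of\/ $\PGL_n$, and let $R$ be the radical of
its commutator pairing. Every irreducible subrepresentation of $k^n$ under the
preimage of\/ $\Pi$ in $\SL_n$ has dimension $d(\Pi)=[\Pi:R]^{1/2}$. Moreover,
$d(\Pi)=\prod_pd(\Pi_p)$.
\end{lemma}

\begin{lemma}
\label{L:sylow}
Suppose that $\Pi$ is irreducible, that $1\ne\Pi_p\subseteq G$, and that $\Pi_p$
fixes a point of~$X_i$. Then $e(\Pi_p,\Pi_p)\subseteq Z\cap L_i'$. If $e$ is trivial
on $\Pi_p$, then $p$ is a torsion prime of a simple factor of~$L_i'$.
\end{lemma}

\begin{lemma}
\label{L:six}
Suppose that $\Pi\subseteq G$ is irreducible, that $e$ is trivial, and that $\Pi$
has an element of order~$6$. Then $G$ has type $E_8$ and $\Pi$ is conjugate to~$J$.
\end{lemma}

\begin{proof}[Proof of Theorem~\textup{\ref{T:irreducible}}]
Since $\Pi$ fixes no point of $X_\Theta$, it is not a $p$-group for any~$p$. Let $i$
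be any element of~$\Theta$. Every Sylow subgroup of $\Pi$ that lies in $G$ fixes a
point of~$X_i$.

First suppose that $G=\PGL_n$ and $\Pi\subseteq G$. By Lemma~\ref{L:typeA} we have
$d(\Pi)=n$, and each $d(\Pi_p)$ divides~$i$. These numbers are pairwise coprime, so
$n$ divides $i$, which is absurd.

Next suppose that $G$ has type $D_4$ and that the image of $\Pi$ in the outer
automorphism group $S_3$ has order~$3$. Then $Z^\Pi=1$, and $\Pi_p\subseteq G$ for
$p\ne3$. All simple factors of $L_i'$ have type $A$, so Lemma~\ref{L:sylow} shows
that $\Pi$ is a $3$-group, a contradiction.

In all remaining cases $\Pi_p\subseteq G$ for every odd~$p$. Suppose that $G$ has
type $B_n$, $C_n$, $D_n$, $G_2$, or $F_4$, or that $G$ has type $A_n$ or $E_6$ and
$\Pi\not\subseteq G$. Then $Z^\Pi$ is a $2$-group; in the last two cases this is
because an outer automorphism inverts~$Z$. All simple factors of $L_i'$ have
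classical type, so Lemma~\ref{L:sylow} shows that $\Pi$ is a $2$-group, again a
contradiction.

Thus $G$ has type $E_6$, $E_7$, or $E_8$, and $\Pi\subseteq G$.
Lemma~\ref{L:sylow} shows that $\Pi_p=1$ for $p\ge5$. Hence
$\Pi=\Pi_2\times\Pi_3$ with both factors nontrivial, and $\Pi$ has an element of
order~$6$.

Suppose $G$ has type~$E_6$. The possible types of $L_i'$ are $D_5$, $A_5$,
$A_1+A_4$, and $A_1+A_2+A_2$. None has $3$ as a torsion prime, so by
Lemma~\ref{L:sylow} the pairing $e$ is nontrivial on $\Pi_3$ and the center of
$L_i'$ has order divisible by~$3$. This excludes $D_5$, so $L_i'$ has no torsion
primes at all. But $e$ is trivial on $\Pi_2$, and this contradicts
Lemma~\ref{L:sylow}.

Suppose $G$ has type~$E_7$. Then $e$ is trivial on $\Pi_3$, so $3$ is a torsion
prime of a factor of $L_i'$, which forces $L_i'$ to have type~$E_6$. The center of
$L_i'$ has order $3$ and $Z$ has order $2$, so $Z\cap L_i'=1$. By
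Lemma~\ref{L:sylow} the pairing $e$ is trivial on $\Pi_2$, and hence on all
of~$\Pi$. This contradicts Lemma~\ref{L:six}.

So $G$ has type $E_8$, and $e$ is trivial. Lemma~\ref{L:six} shows that $\Pi$ is
conjugate to~$J$. Lemma~\ref{L:sylow} with $p=3$ shows that $L_i'$ has a factor of
type $E_6$ or $E_7$, so $i\in\{7,8\}$.
\end{proof}

It remains to prove the lemmas.

\begin{proof}[Proof of Lemma~\textup{\ref{L:typeA}}]
Let $\chi$ be the character of an irreducible subrepresentation. An element of the
preimage of $\Pi$ that lies over $R$ is central, so $|\chi|$ takes the value
$\chi(1)$ on it. Any other element is conjugate to a nontrivial scalar multiple of
itself, so $\chi$ vanishes on it. The orthogonality relations now give
$\chi(1)^2=[\Pi:R]$. The last statement holds because the Sylow subgroups are
orthogonal to one another under the commutator pairing.
\end{proof}

\begin{proof}[Proof of Lemma~\textup{\ref{L:sylow}}]
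By~(1), after conjugating $\Pi$ we may assume that the preimage of $\Pi_p$ in $\Gt$
lies in~$L_i$. The first statement follows.

Suppose that $e$ is trivial on $\Pi_p$ and that $p$ is not a torsion prime of any
factor of~$L_i'$. The preimage of $\Pi_p$ is then abelian, and its Sylow
$p$-subgroup maps onto~$\Pi_p$. By~(3), the group $\Pi_p$ lies in a torus of~$G$.
It therefore lies in its connected centralizer~$M$. Being central in the reductive
group $M$, it lies in every maximal torus of~$M$.

Let $\Pi'$ be the product of the other Sylow subgroups of~$\Pi$. It acts on $M$, and
by~(2) it stabilizes a maximal torus $S$ of~$M$. Consider the endomorphism
\[
\psi\colon S\to S,\qquad \psi(x)=\prod_{a\in\Pi'}a(x).
\]
Its image is a torus that is fixed pointwise by $\Pi'$, and also by
$\Pi_p\subseteq S$. Since $\Pi$ is irreducible, $\psi$ is trivial. But on $\Pi_p$ we
have $\psi(x)=x^{\#\Pi'}$, and this map is injective. Thus $\Pi_p=1$, contrary to
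our hypothesis.
\end{proof}

\begin{proof}[Proof of Lemma~\textup{\ref{L:six}}]
Let $c\in\Pi$ have order $6$, and let $M$ be the image in $G$ of the centralizer in
$\Gt$ of a lift of~$c$. By~(4) the group $M$ is connected and reductive, and it
contains $\Pi$ because $e$ is trivial. The connected center of $M$ is fixed pointwise
by $\Pi$, so $M$ is semisimple. By~(4) again, a basis of its root system is obtained
by deleting one vertex from the extended diagram. The center of $M$ is then cyclic,
of order equal to the coefficient of that vertex in the highest root (or $1$, for the
extra vertex). This center contains~$c$. Among all irreducible root systems, the only
coefficient divisible by $6$ is that of $\alpha_4$ in~$E_8$. So we may assume that
$G=E$, that $M=H$, and that $c$ generates~$C$.

If $\Pi$ lay in a proper parabolic subgroup of $H$, then by~(1) it would centralize a
nontrivial torus. So for $n=2,3,6$ the preimage of $\Pi$ in
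$\SL_2\times\SL_3\times\SL_6$ acts irreducibly on~$k^n$. By Lemma~\ref{L:H}, lifts of
two elements $x,y\in\Pi$ have commutator $(f^3,f^2,f)$ for some $f=f(x,y)\in\mu_6$.
Schur's lemma shows that the radical of the pairing $f$ is~$C$, and
Lemma~\ref{L:typeA}, applied to the image of $\Pi$ in $\PGL_6$, shows that $\Pi/C$ has
order~$36$. A group of order $36$ with a nondegenerate alternating pairing is
isomorphic to $(\Z/6\Z)^2$, so $\Pi$ is generated by $C$ and two elements $x$ and $y$
with $f(x,y)=\zeta$. The components in $\SL_n$ of lifts of $x$ and $y$ have commutator
$\zeta^{6/n}$, so they form a pair conjugate to $x_n,y_n$. Thus $\Pi$ is conjugate
to~$J$.
\end{proof}

\section{The examples over iterated Laurent series fields}
\label{S:laurent}

We continue to assume that $k$ is algebraically closed of characteristic~$0$.

\begin{proof}[Proof of Theorems~\textup{\ref{T:laurent}} and~\textup{\ref{T:fixed}}]
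Let $K=k_r$ have absolute Galois group $\Gamma$, let $G_0$ be a simple adjoint group
over $k$, and let $G$ be the twist of $G_0$ by a homomorphism
$\varphi\colon\Gamma\to(\Aut G_0)(k)$ with finite image~$\Pi$. We claim that a flag
variety $X_\Theta$ of $G$ has index $1$ and no rational point if and only if
condition~(b) of Theorem~\ref{T:fixed} holds.

Both theorems follow from this claim. For Theorem~\ref{T:laurent}, recall from
Section~\ref{S:twists} that every absolutely simple adjoint group over $K$ is such a
twist, and note that $\Gamma$ maps onto $J$ exactly when $r\ge3$. For
Theorem~\ref{T:fixed}, choose $r$ so large that $\Gamma$ maps onto $\Pi$, and apply
Lemma~\ref{L:dictionary}.

Suppose that (b) holds; we may assume that $\Pi=J$. Since $J$ is irreducible,
Lemma~\ref{L:dictionary} shows that $X_\Theta$ has no rational point. Let $D$ be the
algebra of degree $6$ associated to $\varphi\colon\Gamma\to H(k)$. For $p=2,3$ let
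$L$ be the fixed field of $\varphi^{-1}(J_p)$. The image of $J_p$ in $\PGL_6$ is a
$p$-group, so $D_L$ is split by an extension of $p$-power degree and is not a division
algebra. By Lemma~\ref{L:isotropic}, the variety $X_\Theta$ has an $L$-point. The two
fields $L$ have degrees $27$ and $8$, so $X_\Theta$ has index~$1$.

We prove the converse by induction on the rank of~$G_0$. Suppose $X_\Theta$ has index
$1$ and no rational point, so that $\Theta\neq\emptyset$. Assume first that $G$ is
isotropic. Let $M$ be its anisotropic kernel, and let $Y$ be the flag variety of $M$
of type $\Theta\setminus\delta(G)$. By~\eqref{EQ:kernel}, the varieties $Y$ and
$X_\Theta$ have points over the same fields. Lemma~\ref{L:factors} then gives an
absolutely simple factor of $M$ that has a flag variety of index $1$ with no rational
point. This factor has smaller rank than $G_0$, and its field of definition is
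isomorphic to~$k_r$. By induction it has type~$E_8$. But $E_8$ is not a proper
subdiagram of any connected Dynkin diagram.

So $G$ is anisotropic. By Lemma~\ref{L:dictionary}, the group $\Pi$ is irreducible and
each $\Pi_p$ fixes a point of~$X^0_\Theta$. Theorem~\ref{T:irreducible} now gives~(b).
\end{proof}

\begin{proof}[Proof of Corollary~\textup{\ref{C:totaro}}]
Let $X=X_\Theta$ have index $d$ over $K=k_r$. For each prime $p$ choose a finite
extension $K_p$ of $K$ such that $X(K_p)\ne\emptyset$ and $[K_p:K]/d$ is prime to~$p$.
The abelian group $\Gamma$ is the product of its Sylow pro-$p$-subgroups. Let
$\Lambda_p$ be the Sylow pro-$p$-subgroup of $\Gal(\Kb/K_p)$. Then $\prod_p\Lambda_p$
is an open subgroup of $\Gamma$ of index~$d$; let $L$ be its fixed field.

For each $p$ the degree $[LK_p:L]$ is prime to $p$, so $X_L$ has index~$1$. By
Lemma~\ref{L:factors}, Theorem~\ref{T:laurent}, and our hypothesis on $\Theta$, it has
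a rational point. The corresponding closed point of $X$ has degree dividing $d$, and
hence equal to~$d$.
\end{proof}

\section{Zero-cycles on homogeneous spaces}
\label{S:related}

Several cases of Question~\ref{Q:inner} are known to have a positive answer. For groups
of inner type $A_n$ this follows from the basic properties of the Schur index, and for
quadrics it is Springer's theorem~\cite{springer}. Bayer-Fluckiger and
Lenstra~\cite{bayer-lenstra} settled the case of twisted maximal orthogonal
Grassmannians. Gille and Semenov~\cite{gille-semenov} use the norm principle to treat
the last two cases uniformly, together with certain flag varieties of types $E_6$
and~$E_7$.

Question~\ref{Q:classical} includes the problem of whether an anisotropic involution of
the first kind stays anisotropic over extensions of odd degree. This is known for
algebras of Schur index $2$ by work of Parimala, Sridharan, and Suresh~\cite{PSS}. Our
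construction needs two different primes, so it says nothing about that problem. The
case $\Theta=\Delta$ of Question~\ref{Q:otherE8} asks whether a group of type $E_8$ that
splits over extensions of coprime degrees must be split; this goes back to Serre
(see~\cite{totaro}).

The first homogeneous spaces of connected linear groups with index $1$ and no rational
point were found by Florence~\cite{florence}. They have finite stabilizers and are not
projective, and one of them is defined over $\BC((t_1))((t_2))$. By
Theorem~\ref{T:laurent} and Lemma~\ref{L:factors}, no flag variety over that field can be
an example. Parimala's projective example~\cite{parimala}, like ours, uses a discrete
valuation to rule out rational points. Theorem~\ref{T:laurent} shows that her example has
no analogue for unitary groups over any of the fields~$k_r$.

The \emph{Tits $p$-index} of a group records the vertices that become distinguished over
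some extension of degree prime to~$p$; De Clercq and Garibaldi~\cite{DCG} have determined
its possible values. The group in Theorem~\ref{T:main} is anisotropic, yet the vertices
$7$ and $8$ are distinguished in its Tits $p$-index for every~$p$. So even for groups of
inner type, the Tits index need not be the intersection of the Tits $p$-indexes.

Finally, Duncan conjectured that a faithful action of a finite group on a variety is
versal if its restrictions to the Sylow subgroups are. Scavia~\cite{scavia} disproved
this with a del Pezzo surface. The action of $J$ on the flag variety $X_8$ of $E_8$ is
another counterexample. Every twist of $X_8$ by a $J_p$-torsor has a rational point and is
therefore rational, while the twists in Theorem~\ref{T:laurent} have no rational points.
By the criterion of Duncan and Reichstein~\cite[Thm.~1.1]{duncan-reichstein}, the action
of each $J_p$ is versal and the action of $J$ is not.

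\end{document}
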